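\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\inv{^{-1}}
\newcommand\G{\Gamma}
\newcommand\g{\gamma}
\newcommand\Ra{\mathbb R}
\newcommand\Ca{\mathbb C}
\newcommand\Ha{\mathbb H}
\newcommand\cO{\mathcal O}
\newcommand\cL{\mathcal L}
\newcommand\cA{\mathcal A}
\newcommand\fz{\mathfrak z}
\newcommand\fk{\mathfrak k}
\newcommand\fc{\mathfrak c}
\newcommand\fl{\mathfrak l}
\newcommand\fg{\mathfrak g}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Volume preserving actions of $Sp(n,1)$]{Stability of equivariant maps and the measurable classification of volume preserving actions of $Sp(n,1)$}
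\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 18$. We prove that every ergodic, volume preserving $C^2$ action of $Sp(n,1)$, or of a cocompact lattice in it, on a closed manifold is measurably isomorphic to an algebraic action on a double coset space. There is no assumption of hyperbolicity, no invariant geometric structure and no bound on the dimension. For these groups this answers the measurable form of Zimmer's classification question.

The main tool is a nonlinear consequence of the cocycle superrigidity theorem of Fisher and Hitchman: a measurable map which is almost equivariant is close to one which is exactly equivariant. We use it to show that Kazhdan subgroups of $Sp(n,1)$ have large measurable centralizers, and that these centralizers generate a transitive Lie group.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a noncompact simple Lie group with property $(T)$, $\G<G$ a lattice and $M$ a closed manifold. The central question of Zimmer's program \cite{Z2} is whether every ergodic volume preserving action of $G$ or $\G$ on $M$ comes from an algebraic construction. The blow-up examples of Katok--Lewis and Benveniste \cite{KL,BF} show that one cannot in general ask for a smooth conjugacy on all of $M$. The basic evidence for a positive answer is cocycle superrigidity, which says that the {\em derivative} of the action is measurably algebraic. This is due to Zimmer in higher rank \cite{Z1}, see also \cite{FM}, and to Corlette--Zimmer and Fisher--Hitchman for $Sp(n,1)$ and $F_4^{-20}$ \cite{CZ,FH}. The problem is to pass from the derivative to the action.

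In higher rank this has been done under hyperbolicity assumptions, for instance in \cite{GS,DSVX}, and for positive entropy actions of lattices in $SL(n,\Ra)$ on $n$-manifolds \cite{BL}. Recently Rodriguez Hertz and Wang \cite{RW} classified, on an open set of full volume, all real analytic ergodic volume preserving actions of higher rank lattices. All of these proofs use the dynamics of a higher rank abelian subgroup. No such subgroup exists in $Sp(n,1)$, and Fisher and Hitchman already identified this as the obstacle to further applications of their theorem. For lattices in $Sp(n,1)$, Lee and Miller \cite{LM} have shown that smooth volume preserving actions in dimension less than $4n+4$ are isometric. We know of no earlier general classification in the dimensions where non-isometric actions exist.

In this paper we prove a measurable classification in every dimension, for $C^2$ actions of $Sp(n,1)$ and its cocompact lattices with $n\geq18$. The role of abelian subgroups is taken over by the subgroups $Sp(m,1)$ with $2\le m<n/2$. These have property $(T)$, and they have a nonzero fixed vector in every nonzero finite dimensional representation of $Sp(n,1)$.

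Our starting point is the following result, \cite[Theorems 1.3 and 1.4]{FH}. That paper is a research announcement in which the proof is outlined, and we use the statement as it is given there.

\begin{theorem}[Fisher--Hitchman]\label{FH}
Let $G$ be $Sp(n,1)$, $n\ge2$, or $F_4^{-20}$, and let $D$ be $G$ or a lattice in $G$. Let $D$ act ergodically on a standard probability space $\Omega$, preserving the measure. Let $\alpha:D\times\Omega\to H$ be a Borel cocycle into a real linear algebraic group such that $\sup_{g\in B}\ln^+\|\alpha(g,\cdot)\|\in L^2(\Omega)$ for each compact $B\subset D$. Then $\alpha$ is cohomologous to a cocycle $\pi(g)c(g,\omega)$, where $\pi:G\to H$ is a continuous homomorphism and $c$ takes values in a compact group centralizing $\pi(G)$.
\end{theorem}

Subsection \ref{s:stab} states our stability theorem, subsection \ref{s:class} the classification, and subsection \ref{s:app} a further application. The proofs are in section \ref{s:proofs}. All actions on probability spaces are assumed to preserve the measure.

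\subsection{Stability results}\label{s:stab}

Let $\G$ be any lattice in $Sp(n,1)$, $n\geq2$, or in $F_4^{-20}$, with a finite symmetric generating set $S$. Let $M$ be a closed Riemannian manifold. Given an action of $\G$ on a standard probability space $(\Omega,P)$ and a cocycle $\alpha:\G\times\Omega\to\Diff^1(M)$, the group acts on measurable maps $f:\Omega\to M$ by
$$(\g f)(\omega)=\alpha(\g,\g\inv\omega)f(\g\inv\omega).$$
The fixed points are the {\em equivariant} maps. We measure the failure of equivariance by
$$\Delta(f,\eta)=\max_{s\in S}P\{d(sf,f)>\eta\}.$$

\begin{theorem}\label{stability}
For each compact set $\mathcal B\subset\Diff^1(M)$ there are $\eps_0,\delta,A>0$ with the following property. Suppose the action on $\Omega$ is ergodic and $\alpha(s,\omega)\in\mathcal B$ for $s\in S$. If $0<\eta,\beta\le\eps_0$ and $\Delta(f,\eta)\le\beta$, then there is an equivariant map $u:\Omega\to M$ such that
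$$P\{d(u,f)>t\eta\}\le A(\beta+t^{-\delta})\qquad\text{for all }t\geq1.$$
\end{theorem}

\noindent This is related to local rigidity for cocycles, in the forms proved by Fisher--Margulis \cite{FM} and by Popa and Hjorth (see \cite[\S5.6]{Fu}). Here the action on the target is neither linear nor isometric, and nothing is assumed about $f$ on a set of measure $\beta$.

\subsection{Classification results}\label{s:class}

\begin{defn}
Let $L$ be a second countable Lie group, not necessarily connected, $\Lambda<L$ a lattice and $C<L$ a compact subgroup. A homomorphism from a group $D$ to the centralizer of $C$ in $L$ defines an action of $D$ on $C\backslash L/\Lambda$ by left translations. With the image of normalized Haar measure, such an action is called {\em algebraic}.
\end{defn}

\noindent Since $L$ may be disconnected, this includes actions on finite sets and actions by automorphisms of tori and nilmanifolds.

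Let $\{a^t\}$ be a split one-parameter subgroup of $G=Sp(n,1)$. We say that an invariant probability measure $\mu$ for a $C^2$ action of $G$ {\em satisfies the entropy formula} if $h_\mu(a^1)$ equals the integral of the sum of the positive Lyapunov exponents of $a^1$. By Pesin's formula and Ruelle's inequality, this holds for almost every $G$-ergodic component of an absolutely continuous invariant probability measure.

\begin{theorem}\label{mainG}
Let $G=Sp(n,1)$, $n\geq18$, act $C^2$ on a closed manifold $M$. Let $\mu$ be an ergodic invariant probability measure which satisfies the entropy formula. Then $(M,\mu)$ is measurably isomorphic, as a $G$-space, to an algebraic action on some $C\backslash L/\Lambda$. Moreover $\dim L-\dim C\le\dim M$, with equality if $\mu$ is absolutely continuous.
\end{theorem}

\begin{theorem}\label{mainGamma}
Let $\G$ be a cocompact lattice in $Sp(n,1)$, $n\geq18$, acting by volume preserving $C^2$ diffeomorphisms on a closed manifold $M$. Then almost every ergodic component of the action is measurably isomorphic to an algebraic action of $\G$ on some $C\backslash L/\Lambda$. Moreover $\dim L-\dim C\le\dim M$, with equality if the volume is ergodic.
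\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item The bound $n\geq18$ comes from Lemma \ref{saturated}, and we do not expect it to be necessary. Our proof does not cover smaller $n$, the group $F_4^{-20}$, or non-uniform lattices.
\item Unlike \cite{RW}, we do not claim that the isomorphism is smooth on an open set.
\end{enumerate}

Here is the plan of the proof. Theorem \ref{FH} gives a compact extension $X$ of $M$ over which the derivative is a representation $V$ of $G$. A small translation by a vector of $V$ fixed by $Sp(m,1)$ is almost equivariant for that subgroup, and Theorem \ref{stability} corrects it. An entropy argument shows that the resulting image measure is invariant under all of $G$. From this we obtain many automorphisms of $X$ commuting with $Sp(m,1)$. The centralizer of each conjugate of $Sp(m,1)$ is a Lie group, and these Lie groups overlap enough to generate a Lie group. Finally we show that this group is transitive.

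Some of the ingredients have precedents. Passing to a bundle of frames and assembling a Lie group from smaller ones is the strategy of \cite{DSVX}. Joinings of frames, and an average over the $G$-fixed directions, appear in the analytic setting in \cite{RW}. Deducing invariance from maximal entropy rests on \cite{LY}, and is used in the Zimmer program in \cite{BRW}.

\subsection{A further application}\label{s:app}

Applying Theorem \ref{stability} to the identity map of $M$ shows that invariant measures persist under perturbation of an arbitrary action.

\begin{cor}
Let $\G$ be as in Theorem \ref{stability}. Let $\rho_i\to\rho$ be $C^1$ actions of $\G$ on a closed manifold $M$, converging in the $C^1$ topology, and let $\mu$ be an ergodic $\rho$-invariant probability measure. For large $i$ there are measurable maps $u_i:M\to M$ with $u_i\circ\rho(\g)=\rho_i(\g)\circ u_i$ $\mu$-almost everywhere, and $u_i$ tends to the identity in measure. In particular $\mu$ is a limit of ergodic $\rho_i$-invariant measures.
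\end{cor}

\section{Proofs}\label{s:proofs}

The first two subsections prove Theorem \ref{stability} and the others prove the classification. By property $(T)$ there is a constant $\lambda$ such that every ergodic action of $\G$ satisfies
\begin{equation}\label{gap}
\Big\|h-\int h\Big\|_2^2\le\lambda\sum_{s\in S}\|h\circ s-h\|_2^2\qquad(h\in L^2).
\end{equation}

\subsection{Removing the exceptional set}

We fix $\G,S,M,\mathcal B$ as in Theorem \ref{stability}. Constants depend only on these data, and $|\g|$ denotes word length.

\begin{lemma}\label{majority}
There are $\beta_0>0$ and $K\geq2$ such that, whenever $\Delta(f,\eta)\le\beta$ and $0<\beta\le\beta_0$, there is a map $f'$ with
$$\Delta(f',K\eta)\le\beta/2,\quad P\{f'\ne f\}\le K\beta,\quad f'(\omega)\in\{(\g f)(\omega):|\g|\le K\}.$$
\end{lemma}

\begin{proof}
Otherwise, for each integer $i\geq2$ there is a counterexample $(\Omega,\alpha,f,\eta,\beta)$ with $K=i$ and $\beta\le1/i$. We suppress the index $i$. Let $B\geq2$ be an integer bounding the Lipschitz constants in $\mathcal B$. For $t\geq|\g|B^{|\g|}$ we have $P\{d(\g f,f)>t\eta\}\le|\g|\beta$. After passing to a subsequence, the limits
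$$\lim_{t\to\infty}\lim_{i\to\infty}\beta\inv P\{d(\g f,\g'f)>t\eta\}\qquad(t\in\mathbb N)$$
exist and are finite. Since each group element acts by a bi-Lipschitz map, they have the form $\varphi(\g\inv\g')$.

Fix a finite set $\Sigma\subset\G$ and $\eps>0$. Call $\omega$ {\em exceptional} if one of the distances $d(\g f(\omega),\g'f(\omega))$ with $\g,\g'\in\Sigma$ lies in $(t\eta,Bt\eta]$. If $t$ is large and then $i$ is large, the exceptional set has measure at most $\eps\beta$. At any other point, the condition $d(\g f(\omega),\g'f(\omega))\le t\eta$ defines an equivalence relation $\sim_\omega$ on $\Sigma$. For a signed measure $m$ on $\Sigma$, let $m_\omega$ be its image in $\ell^2(\Sigma/{\sim_\omega})$. If $m$ has total mass zero, then
\begin{equation}\label{cnd}
\|m_\omega\|^2=-\sum_{\g\not\sim_\omega\g'}m(\g)m(\g').
\end{equation}
Integrating and letting $\eps\to0$ shows that $\varphi$ is conditionally negative definite. By property $(T)$, $\varphi(\g)=\|\g\xi-\xi\|^2$ for a vector $\xi$ in an orthogonal representation without invariant vectors.

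Let $\nu$ be the $k$th convolution power of the uniform measure on $S\cup\{1\}$, with $k$ so large that $\|s\nu\xi-\nu\xi\|^2\le\eps$ for $s\in S$. Take $\Sigma$ to be the ball of radius $k+1$, then $t$ large, then $i$ large. In what follows implied constants do not depend on $\eps$. By \eqref{cnd}, the integral of $\|(s\nu)_\omega-\nu_\omega\|^2$ over the non-exceptional points is $O(\eps\beta)$. Put
$$h(\omega)=(\nu\times\nu)\{(\g,\g'):d(\g f(\omega),\g'f(\omega))>t\eta\}.$$
If $\omega$ and $s\inv\omega$ are not exceptional, then for $\g,\g'$ in the support of $\nu$ we have $\g\sim_{s\inv\omega}\g'$ exactly when $s\g\sim_\omega s\g'$. Hence
$$h(\omega)=1-\|\nu_\omega\|^2,\qquad h(s\inv\omega)=1-\|(s\nu)_\omega\|^2.$$
It follows that $\|h\circ s-h\|_2^2=O(\eps\beta)$. Also $\int h=O(\beta)$, because $\varphi$ is bounded. Since $\beta\to0$, \eqref{gap} gives $\int h^2=O(\eps\beta)$.

So, outside a set of measure $O(\eps\beta)$, some class of $\sim_\omega$ has $\nu$-mass greater than $0.9$. At such points put $f'(\omega)=(\g f)(\omega)$, with $\g$ in this class and in the support of $\nu$, taking $\g=1$ when possible. Elsewhere put $f'=f$. The majority classes of $\nu_\omega$ and $(s\nu)_\omega$ coincide unless $\|(s\nu)_\omega-\nu_\omega\|>1$. Therefore $\Delta(f',t\eta)=O(\eps\beta)$, which is at most $\beta/2$ for small $\eps$. Finally, $f'(\omega)\neq f(\omega)$ only if $d(\g f(\omega),f(\omega))>t\eta$ for some $|\g|\le k$, so $P\{f'\ne f\}\le k|\Sigma|\beta$. As $k$ and $t$ are independent of $i$, this is a contradiction for large $i$.
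\end{proof}

Suppose $\Delta(f,\eta)\le\beta\le\beta_0$. Iterating the lemma gives maps $f_0=f,f_1,f_2,\dots$ with $\Delta(f_j,K^j\eta)\le2^{-j}\beta$. Almost everywhere they are eventually equal to a map $f^*$, and
\begin{equation}\label{star1}
P\{f^*\ne f_j\}\le 2^{1-j}K\beta,\qquad f_j(\omega)\in\{(\g f)(\omega):|\g|\le Kj\}.
\end{equation}
Consequently there are constants $A_0,\delta_0>0$ such that
\begin{equation}\label{star2}
\Delta(f^*,t\eta)\le A_0t^{-\delta_0}\qquad(t\geq1).
\end{equation}

\subsection{Linearization and the proof of stability}

The tail bound \eqref{star2} gives the integrability needed to apply Theorem \ref{FH} to the affine group. It matters here that the target in that theorem need not be reductive.

\begin{lemma}\label{linear}
There are $\eta_0,K_1>0$ such that, if $\eta\le\eta_0$ and $\Delta(f,t\eta)\le A_0t^{-\delta_0}$ for all $t\geq1$, then there is a map $f'$ with $d(f',f)\le K_1\eta$ everywhere and $\Delta(f',\eta/2)\le\beta_0$.
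\end{lemma}

\begin{proof}
Otherwise take a sequence of counterexamples with $\eta\to0$ and $K_1\to\infty$. Identify all tangent spaces with $\Ra^d$ by a Borel orthonormal framing, and put $\chi_\omega(v)=\exp_{f(\omega)}(\eta v)$. If $d(\alpha(\g,\omega)f(\omega),f(\g\omega))\le\sqrt\eta$, let $c(\g,\omega)\in\Aff(\Ra^d)$ be the first order Taylor polynomial at $0$ of
$$\chi_{\g\omega}\inv\circ\alpha(\g,\omega)\circ\chi_\omega.$$
Otherwise let it be the identity. For fixed $\g$, the linear parts stay in a compact subset of $GL(d,\Ra)$ and the translation parts have uniform polynomial tails. Since $\mathcal B$ is compact, the difference between the displayed map and $c(\g,\omega)$ tends to zero in probability, in the $C^1$ norm on any bounded set.

Consider the law of $(c(\g,\g'\omega))_{\g,\g'}$ on $\Xi=\Aff(\Ra^d)^{\G\times\G}$. It is invariant under right translation of the second index. These laws are tight, so we may assume they converge weakly. The limit is ergodic, because \eqref{gap} passes to the limit for bounded continuous functions. For the limit measure, $c(\g,\xi)=\xi_{\g,1}$ is a cocycle, and the tail bounds give the hypothesis of Theorem \ref{FH}.

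A semisimple group of affine maps has a nonempty affine subspace of fixed points, and a commuting compact group fixes a point of this subspace. So Theorem \ref{FH} gives a measurable $v:\Xi\to\Ra^d$ with $v(\g\xi)=c(\g,\xi)v(\xi)$. By Lusin's theorem there is a bounded continuous $\tilde v$ such that each closed set $\{|\tilde v(s\xi)-c(s,\xi)\tilde v(\xi)|\geq1/4\}$ has limit measure less than $\beta_0/2$. Pull $\tilde v$ back to $\Omega$ and put $f'(\omega)=\chi_\omega(\tilde v(\omega))$. Far enough along the sequence, $f'$ has the required properties, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stability}]
Put $\eta_k=2^{-k}\eta$ and $g_0=f^*$. Suppose $g_k$ satisfies \eqref{star2} at scale $\eta_k$. Let $g_k'$ be given by Lemma \ref{linear}, and let $g_{k+1}=(g_k')^*$, formed at scale $\eta_{k+1}$ with $\beta=\beta_0$.

We claim that $P\{d(g_{k+1},g_k)>t\eta_k\}=O(t^{-\delta})$ for some $\delta>0$, uniformly in $k$. Indeed $d(g_k',g_k)\le K_1\eta_k$, so $\Delta(g_k',t\eta_k)=O(t^{-\delta_0})$. By a union bound there is a constant $A_1$ such that
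$$P\Big\{\max_{|\g|\le Kj}d(\g g_k',g_k')>t\eta_k\Big\}\le A_1^{\,j}\,t^{-\delta_0}.$$
The claim follows from \eqref{star1}, with $j$ a small multiple of $\ln t$.

Apply the claim with $2^{k/2}t$ in place of $t$ and sum over $k$. We find that $g_k$ converges almost everywhere to a map $u$ with $P\{d(u,g_0)>t\eta\}=O(t^{-\delta})$. This map is equivariant by \eqref{star2}, and $P\{g_0\neq f\}\le2K\beta$.
\end{proof}

\subsection{Frames as coordinates}\label{s:frames}

From now on $G$, $M$ and $\mu$ are as in Theorem \ref{mainG}, and $M$ is embedded in some $\Ra^q$. Apply Theorem \ref{FH} to the derivative. We get a representation $\pi$ of $G$ on $V=\Ra^{\dim M}$, a compact group $C<GL(V)$ commuting with it, and a measurable framing in which the derivative of $g$ lies in $\pi(g)C$. Give $V$ a $C$-invariant inner product.

Let $p:F\to M$ be the bundle of linear isomorphisms $x:V\to T_{px}M$, regarded as a subset of $\Ra^q\times\Hom(V,\Ra^q)$. Let $G$ act on $F$ by
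$$g\cdot x=Dg\circ x\circ\pi(g)\inv.$$
Haar measure on the $C$-orbits of the framing defines an invariant lift $\hat\mu$ of $\mu$. By the usual reduction of a compact cocycle to its minimal range, we may take $\hat\mu$ ergodic. We write $X=(F,\hat\mu)$, and $\iota:X\to F$ for the identity map. The group $C$ acts on $X$ commuting with $G$, with quotient $(M,\mu)$. If $\tau\in GL(V)$ and $x\mapsto x\tau$ preserves $\hat\mu$, then $\tau\in C$. The topology of the Polish group $\Aut(X)$ is defined by the subadditive length
$$\|T\|=\int\min(1,|Tx-x|)\,d\hat\mu(x).$$

Put $N=n+1$. By a {\em subspace} we mean a positive definite quaternionic subspace $E\subset\Ha^{n,1}$, possibly zero, whose codimension $c(E)$ is at least $2$. Its pointwise stabilizer is $G_E\cong Sp(c(E)-1,1)$, which has property $(T)$ if $c(E)\geq3$. The compact group $K_E=Sp(E)$ commutes with $G_E$. We write $K_w$ for $K_{\Ha w}$. We will use several times that
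\begin{equation}\label{refl}
\Lie G_E\text{ is spanned by the algebras }\Lie K_w,
\end{equation}
where $w$ ranges over any nonempty open set of positive vectors in $E^\perp$. Indeed, by analyticity the span is a nonzero ideal.

Let $\G_0<G$ be the cocompact arithmetic lattice defined by the form $|x_1|^2+\dots+|x_n|^2-\sqrt2|x_0|^2$ over the Hamilton quaternions over $\mathbb Q(\sqrt2)$. The subspaces defined over this algebra are dense, and for them $\G_0\cap G_E$ is a cocompact arithmetic lattice in $G_E$.

Below, $D$ is a cocompact arithmetic lattice in some $G_E$, with generating set $S$. It is ergodic on $X$ by Moore's theorem \cite{Z1}. If $c(E)\geq3$, then $\Omega$ denotes any ergodic $D$-space, and \eqref{gap} holds with a uniform constant. If $c(E)=2$, we only allow $\Omega=X$. Then \eqref{gap} still holds, since $D$ is not amenable and, by \cite{Cw}, a tensor power of $L^2_0(X)$ embeds in a multiple of the regular representation of $G$.

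A family of random variables $\xi$ is {\em tame} if $\int|\xi|^\delta$ is uniformly bounded for some $\delta>0$. Given a small parameter $r$, we write $\xi=o_*(1)$ if
$$P\{|\xi|>r^\kappa\}\le r^\kappa$$
for all small $r$, with a uniform $\kappa>0$ and a uniform threshold for $r$. We write $\xi=o_*(r)$ if $\xi/r=o_*(1)$. The exponent $\kappa$ may decrease from line to line. A tame variable times $o_*(1)$ is $o_*(1)$. Theorem \ref{stability} implies that a map which is equivariant up to $o_*(r)$ is within $o_*(r)$ of an equivariant map, and likewise for $o_*(1)$.

By \eqref{gap}, applying $S$ enlarges any set of measure at most $1/2$ by a definite factor. So a real function which changes by a bounded amount under $S$ has uniformly exponential tails about its median. Fix $R$ with $\hat\mu\{\|x\|+\|x\inv\|<R\}>3/4$. A {\em frame} on $\Omega$ is a $D$-equivariant map $\psi:\Omega\to F$ such that $\|\psi\|+\|\psi\inv\|\le R$ with probability at least $1/2$. The preceding remark, applied to logarithms, shows that $\|\psi\|$ and $\|\psi\inv\|$ are tame, uniformly over all frames.

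\begin{lemma}\label{constant}
Let $W$ be a finite dimensional representation of $G_E$. Suppose $w:\Omega\to W$ is tame and $w(s\omega)-sw(\omega)=o_*(1)$ for $s\in S$. Then $w=z+o_*(1)$ for a bounded constant $z\in W^{G_E}$.
\end{lemma}

\begin{proof}
By complete reducibility we may treat two cases separately. Suppose $W$ is trivial. Truncate each coordinate of $w$ at $\pm r^{-\kappa/4}$. This changes $w$ on a set of polynomially small measure, and the result is almost invariant in $L^2$ with polynomially small error. Now apply \eqref{gap}.

Suppose $W^{G_E}=0$. Intersect the non-expanded subspaces of all loxodromic elements of $D$. By Borel density the result is a $G_E$-module with no expansion, so it is zero. Thus there are finitely many $\g_i\in D$ and $b>0$ such that $\max_i|\g_i^jv|\geq be^{bj}|v|$ for all $v\in W$ and $j\geq0$. If $j$ is a small multiple of $\ln(1/r)$, then $w(\g_i^j\omega)=\g_i^jw(\omega)+o_*(1)$. The left side is tame, so $w=o_*(1)$.
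\end{proof}

\begin{lemma}\label{compare}
Let $\psi,\psi'$ be frames on $\Omega$, and let $\eta$ be the median of $|p\psi'-p\psi|$. If $\eta$ is small, there are constants $z\in V^{G_E}$ and $\tau\in GL(V)$ such that, with parameter $\eta$,
$$p\psi'-p\psi=\psi z+o_*(\eta),\qquad \psi'=\psi\tau+o_*(1).$$
Here $|z|$ is comparable to $\eta$, and $\tau^{\pm1}$ is bounded and commutes with $\pi(G_E)$. If $\eta=0$, the errors vanish.
\end{lemma}

\begin{proof}
Put $u=p\psi$ and $u'=p\psi'$. By ergodicity, either $u=u'$ almost everywhere or $u\neq u'$ almost everywhere. In the second case $\ln|u'-u|$ changes by a bounded amount under $S$, so $|u'-u|/\eta$ is tame. Let $\Pi$ be the orthogonal projection onto $T_uM$. The functions
$$\eta\inv\psi\inv\Pi(u'-u)\quad\text{and}\quad\psi\inv\Pi\psi'$$
are tame. By Taylor's formula they are equivariant, for $\pi$ and for conjugation by $\pi$ respectively, up to $\eta$ times a tame error. Apply Lemma \ref{constant}. The lower bound on $|z|$ holds because $|u'-u|\geq\eta$ with probability at least $1/2$, and the bound on $\tau\inv$ follows by symmetry. When $u=u'$, the second function is exactly equivariant, hence constant.
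\end{proof}

We call $\eta,z,\tau$ the {\em parameters} of the pair $(\psi,\psi')$. If the two frames are close in measure, then $\tau$ is close to $1$. For three frames, with $\eta=\max(\eta_{12},\eta_{23})$, the lemma gives
\begin{equation}\label{compose}
z_{13}=z_{12}+\tau_{12}z_{23}+O(\eta^{1+\kappa}),\qquad\tau_{13}=\tau_{12}\tau_{23}+O(\eta^\kappa).
\end{equation}

\subsection{Centralizers are Lie groups}

Let $Z(D)$ be the centralizer of $D$ in $\Aut(X)$. It contains $C$. The two coordinates $(x,x')$ of an ergodic $D$-invariant self-joining of $X$ are frames, so such a joining has parameters. In particular so does each $T\in Z(D)$, through the pair $(\iota,\iota\circ T)$. Since $x$ and $x'$ have the same law, any limit of $\tau$ as $\eta\to0$ preserves $\hat\mu$. Thus
\begin{equation}\label{nearC}
\operatorname{dist}(\tau,C)\to0\quad\text{as }\eta\to0.
\end{equation}
In particular, $T$ approaches $C$ in $\Aut(X)$ as $\eta(T)\to0$.

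\begin{lemma}\label{graph}
If $c(E)\geq3$, then every ergodic $D$-invariant self-joining $J$ of $X$ with $\eta$ small enough is the graph of an element of $Z(D)$.
\end{lemma}

\begin{proof}
Consider all ergodic invariant laws of triples $(x,x',x'')$ in which $(x,x')$ and $(x,x'')$ both have law $J$. By \eqref{compose}, the pair $(x',x'')$ has $z$ small and $\tau$ close to $1$. Let $\sigma$ be the supremum of $|z|$ over these laws.

Given one such law, glue two copies of it relatively independently to get $(x,x',x'',x''')$, where $(x,x'',x''')$ is distributed as $(x,x',x'')$. Pass to an ergodic component. Then $(x,x',x''')$ is again a triple of our kind, and by \eqref{compose} its value of $|z|$ is at least $3/2$ times the original one. Hence $\sigma=0$.

So in each triple $x''=x'\tau$, where $\tau\in C$ is close to $1$. The elements $\tau$ which occur are exactly those that preserve $J$ when acting on the second coordinate. They form a small subgroup of the Lie group $C$, which must be trivial. Applied to the ergodic components of the relatively independent square of $J$ over $x$, this shows that $x'$ is a function of $x$. By symmetry $x$ is a function of $x'$.
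\end{proof}

\begin{lemma}\label{lie}
The group $Z(D)$ is a Lie group.
\end{lemma}

\begin{proof}
If $T$ is close to $1$, then $|z(T^2)|\geq\frac32|z(T)|$ by \eqref{compose}. So a small subgroup has $z=0$, lies in $C$, and is trivial. By the Gleason--Yamabe theorem \cite{MZ} it remains to prove local compactness.

The median of $|pT'-pT|$ is $\eta(T'T\inv)$. Suppose $\eta(T),\eta(T')\le r$ with $r$ small. By Lemma \ref{compare}, if $|z(T)-z(T')|$ is at most a small multiple of $r$, then $\eta(T'T\inv)\le r/2$. Use this repeatedly, with right translations and the pigeonhole principle. It shows that every sequence in a small neighborhood of $1$ has a subsequence with $\eta(T_jT_i\inv)\to0$ as $i,j\to\infty$.

By \eqref{nearC} we may assume that $T_{i+1}T_i\inv$ is within $2^{-i}$ of $C$. As $C$ acts isometrically on $F$, there are $c_i\in C$ such that $c_iT_i$ is Cauchy in measure. Since $C$ is compact, a subsequence of $T_i$ converges in measure to a measure preserving map. The same applies to $T_i\inv$, so a subsequence converges in $\Aut(X)$.
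\end{proof}

Let $\fc$ be the Lie algebra of $C$.

\begin{lemma}\label{theta}
For each frame $\psi$ on $X$ close enough to $\iota$ in measure, there is a linear map $\theta_\psi:\Lie Z(D)\to V^{G_E}$ such that, with parameter $|Y|$ and uniformly in $\psi$,
\begin{equation}\label{deriv}
p\psi\circ\exp Y=p\psi+\psi\,\theta_\psi(Y)+o_*(|Y|),\qquad\psi\circ\exp Y=\psi+o_*(1).
\end{equation}
The map $\theta=\theta_\iota$ has kernel $\fc$, and $\theta_\psi\to\theta$ as $\psi\to\iota$.
\end{lemma}

\begin{proof}
Let $z(Y),\tau(Y)$ be the parameters of $(\psi,\psi\circ\exp Y)$. For $Y$ in a fixed small ball, $z(Y)$ is small and $\tau(Y)$ is close to $1$. By \eqref{compose}, $|z(2Y)|\geq\frac32|z(Y)|$, so $z(Y)=O(|Y|^{1/2})$. Likewise
$$|\tau(Y)-1|\le\tfrac23|\tau(2Y)-1|+O(|Y|^{\kappa}),$$
so $\tau(Y)=1+O(|Y|^\kappa)$ with a smaller $\kappa$. Using \eqref{compose} again gives $z(2Y)-2z(Y)=O(|Y|^\kappa|z(Y)|)$. Hence $\theta_\psi(Y)=\lim2^jz(2^{-j}Y)$ exists, and
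$$z(Y)=O(|Y|),\qquad z(Y)-\theta_\psi(Y)=O(|Y|^\kappa|z(Y)|).$$
This proves \eqref{deriv}. The elements $\exp Y\exp Y'$ and $\exp(Y+Y')$ differ only in second order, so \eqref{compose} shows that $\theta_\psi$ is additive. It is locally bounded, hence linear.

For small $Y$, the last estimate shows that $\theta(Y)=0$ exactly when $z(Y)=0$, that is, when $\exp Y\in C$. Finally, comparing \eqref{deriv} for $\psi$ and for $\iota$ at a fixed small value of $|Y|$ gives $\limsup_{\psi\to\iota}\|\theta_\psi-\theta\|=O(|Y|^\kappa)$.
\end{proof}

It follows that any $T\in Z(D)$ with $\eta$ small can be written $c\exp Y$, with $c\in C$ and $Y$ small in a fixed complement of $\fc$. Then $|Y|$ is comparable to $\eta$, so
\begin{equation}\label{small}
T\in C\cdot Z(D)^\circ,\qquad z(T)\in\theta(\Lie Z(D))+O(\eta^{1+\kappa}).
\end{equation}

Let $Z_E$ be the centralizer of $G_E$ in $\Aut(X)$. It is a closed subgroup of $Z(D)$, so it is a Lie group. We denote its Lie algebra by $\fz_E$. In fact $Z(D)^\circ=Z_E^\circ$. To see this, note that $\dim Z(D')\le\dim V+\dim C$ for every $D'$ commensurable with $D$, and choose $D'<D$ of finite index for which this dimension is maximal. Then $Z(D')^\circ$ is normalized by the commensurator of $D$. The commensurator is dense, so $G_E$ normalizes $Z(D')^\circ$. By Borel density $G_E$ acts trivially on its Lie algebra, since $D'$ does.

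If $E\subset E'$, then $\fc\subset\fz_E\subset\fz_{E'}$. By \eqref{deriv}, the maps $\theta:\fz_E\to V^{G_E}$ are compatible with these inclusions, and with the actions of $G$ and $C$.

\subsection{Producing elements of the centralizer}

In this subsection $c(E)\geq3$.

\begin{lemma}\label{entropy}
If $u:X\to M$ is $D$-equivariant and close enough to $p$ in measure, then $\nu=u_*\hat\mu$ is $G$-invariant.
\end{lemma}

\begin{proof}
Fix a loxodromic $\g\in D$. By \cite{LY}, the entropy formula is equivalent to absolute continuity of the conditional measures on unstable manifolds. Up to conjugacy in $G$, the element $\g$ is a product of some $a^t$, $t>0$, and a commuting elliptic element, and then it has the same unstable manifolds as $a^1$. So $\mu$ satisfies the entropy formula for $\g$.

Consider the relatively independent square of $X$ over $u$. Almost every $D$-ergodic component of it is a self-joining of $X$ on which $u(x)=u(x')$. It therefore has small $\eta$, and is a graph by Lemma \ref{graph}. Thus $x'$ is determined by $x$ and a $\g$-invariant function. So the square has entropy zero relative to its first coordinate, which means that $X$ has entropy zero relative to $u$. Hence
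$$h_\nu(\g)=h_{\hat\mu}(\g)\geq h_\mu(\g).$$

Let $\chi(\nu)$ be the integrated sum of the positive exponents of $\g$. It is upper semicontinuous in $\nu$, being the infimum over $j$ of $\frac1j\int\ln\|\bigwedge^*D\g^j\|\,d\nu$. By Theorem \ref{FH} for $D$, the exponents for $\nu$ and for $\mu$ are those of $\g$ in finite dimensional representations of $G_E$. So they are integer multiples of a fixed number. For $\nu$ close to $\mu$ it follows that
$$\chi(\nu)\le\chi(\mu)=h_\mu(\g)\le h_\nu(\g).$$
By Ruelle's inequality and \cite{LY}, $\nu$ has absolutely continuous conditional measures on the unstable manifolds of $\g$.

Let $U^+<G$ be the horospherical subgroup expanded by $\g$. It preserves each unstable manifold and acts on it by diffeomorphisms. Translation is continuous in $L^1$ on each leaf, so the total variation norm $\|g_*\nu-\nu\|$ tends to $0$ as $g\to1$ in $U^+$. But this norm is unchanged when $g$ is replaced by $\g^{-j}g\g^j$. Hence $U^+$ preserves $\nu$. The same argument for $\g\inv$ applies to the opposite horospherical subgroup, and the two generate $G$.
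\end{proof}

\begin{prop}\label{produce}
If $\dim E\geq2$, then $\theta(\fz_E)\supset\fk_EV^{G_E}$, where $\fk_E=\Lie K_E$.
\end{prop}

\begin{proof}
Fix $v\in V^{G_E}$ and $k\in K_E$. Let $f(x)$ be a point of $M$ nearest to $px+rxv$. Then $f$ is $D$-equivariant up to $o_*(r)$. Theorem \ref{stability} gives a $D$-equivariant map
$$u(x)=px+rxv+o_*(r).$$
The map $u'=k\circ u\circ k\inv$ is also $D$-equivariant, and $u'(x)=px+rx\pi(k)v+o_*(r)$. By Lemma \ref{entropy}, $u$ and $u'$ have the same law. So there is an ergodic $D$-invariant self-joining of $X$ on which $u(x)=u'(x')$. Its parameters satisfy $\eta=O(r)$ and
$$z=r\big(v-\tau\pi(k)v\big)+O(r^{1+\kappa}).$$
It is a graph by Lemma \ref{graph}. Let $r\to0$, and use \eqref{nearC} and \eqref{small}. We find $c\in C$ with $v-c\pi(k)v\in\theta(\fz_E)$.

Thus, in the $K_E\times C$-module $V^{G_E}/\theta(\fz_E)$, each $K_E$-orbit lies in a $C$-orbit. All points of such an orbit have the same stabilizer in $K_E$, so stabilizers are normal. The group $K_E$ is simple of rank at least two. A vector in an irreducible real submodule for a maximal torus has a stabilizer of positive dimension, and is therefore fixed by $K_E$. These vectors span, so $K_E$ acts trivially on the quotient.
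\end{proof}

\subsection{Overlaps between the centralizers}

Call a subspace {\em small} if its codimension is $\lfloor(N-1)/2\rfloor$. The next lemma holds for any finite dimensional representation $V$ of $G$. We will also apply it with $G_{E_0}$ in place of $G$ and $c(E_0)$ in place of $N$.

\begin{lemma}\label{rep}
Let $E_1$ be small. Let $(K,W)$ be either $(G,V)$, or $(K_E,V^{G_E})$ with $E\supset E_1$, and let $\fk=\Lie K$. Then $W$ is spanned by the $K$-translates of $V^{G_{E_1}}$, and $\fk W$ is spanned by the $K$-translates of $\fk_{E_1}V^{G_{E_1}}$.
\end{lemma}

\begin{proof}
We may complexify and assume $V$ irreducible. Then $G$ becomes $Sp(U)$ with $U=\Ca^{2N}$, and $E$ becomes a symplectic subspace $U_E$. Note that $\dim U_{E_1}\geq N+1$.

By Weyl's construction \cite[\S17.3]{FuH} there are equivariant surjections $U^{\otimes l}\to\mathbb S_\lambda(U)\to V$, where $\mathbb S_\lambda$ is a Schur functor with at most $N$ rows. The composite kills every tensor having the invariant bivector $\varpi$ in two of its slots. By the first fundamental theorem of invariant theory, the $G_E$-invariant tensors are spanned by products of vectors in $U_E$ and copies of $\varpi-\varpi_{U_E}$. So $V^{G_E}$ is the image of $\mathbb S_\lambda(U_E)$. In both cases, then, $K=Sp(U')$ and $W$ is the image of $\mathbb S_\lambda(U')$, where $U'$ is $U$ or $U_E$.

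Since $\mathbb S_\lambda(U')$ is irreducible under $GL(U')$, it is spanned by the spaces $\mathbb S_\lambda(U_0)$ with $U_0\subset U'$ of dimension $N$. The algebra $\fk$ is spanned by the maps $\langle y,\cdot\rangle y$ with $y\in U'$. For a dense set of pairs $(U_0,y)$, the space $U_0+\Ca y$ lies in a symplectic subspace of $U'$ of the same dimension as $U_{E_1}$. Any such subspace is a $K$-translate of $U_{E_1}$. Both claims follow.
\end{proof}

\begin{lemma}\label{span}
Let $E_0\subset E_1\subset E$, with $c(E)\geq3$ and $c(E_1)=\lfloor(c(E_0)-1)/2\rfloor$. Put $K=K_E\cap G_{E_0}$. Then $\fz_E$ is spanned by the algebras $\fz_{kE_1}$, where $k$ ranges over any nonempty open subset of $K$.
\end{lemma}

\begin{proof}
By analyticity the span $\mathfrak s$ does not depend on the open set. Apply Lemma \ref{rep} to $G_{E_0}$, and Proposition \ref{produce} to $E_1$. This gives
$$\theta(\mathfrak s)\supset\fk V^{G_E},\qquad V^{G_E}=V^{G_{E_1}}+\fk V^{G_E}.$$
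So it suffices to show that any $Y\in\fz_E$ with $\theta(Y)\in V^{G_{E_1}}$ lies in $\fz_{E_1}$.

Consider the nonempty open set of $w\in E_1^\perp\setminus E$ for which $E'=E+\Ha w$ is positive definite. Then $c(E')\geq2$. The compact group $K_w$ acts on $\fz_{E'}$, trivially on $\fc=\ker\theta$, and it fixes $Y$ modulo $\fc$. So it fixes $Y$. By \eqref{refl}, $\exp(tY)$ commutes with $G_{E_1}$.
\end{proof}

From now on all subspaces have codimension at least $3$. Call a collection $\mathcal C$ of subspaces {\em saturated} if it has two properties. It is closed under passing to smaller subspaces, and it contains $E$ whenever $\fz_E$ is spanned by algebras $\fz_{E'}$ with $E'\subset E$ and $E'\in\mathcal C$.

\begin{lemma}\label{saturated}
A saturated collection $\mathcal C$ contains every subspace if either
\begin{itemize}
\item[\rm a.] it contains every small subspace, or
\item[\rm b.] for one small subspace $E$, it contains every subspace containing $E$.
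\end{itemize}
\end{lemma}

\begin{proof}
Every subspace lies in one of codimension $3$. So case (a) is Lemma \ref{span} with $E_0=0$.

Call a small subspace {\em good} if it has the property in (b). Suppose $E'$ is good, $E$ is small, and $E+E'=E\oplus\Ha w$ is positive definite, with $w\perp E$. We claim that $E$ is good. Let $E''\supset E$ have codimension $3$. Consider the subspaces $E\subset E_1\subset E''$ with $c(E_1)=\lfloor(c(E)-1)/2\rfloor$. Since $N\geq19$, we have $c(E)\geq9$ and $c(E_1)\geq4$. So some $E_1$ is orthogonal to $w$. For all nearby $E_1$, the space $E_1+\Ha w$ is positive definite, has codimension at least $3$, and contains $E'$. These $E_1$ therefore belong to $\mathcal C$. By Lemma \ref{span} so does $E''$, which proves the claim.

The elements $g\in G$ for which $gE$ can be reached from $E$ by such steps form a subgroup. It contains $K_w$ for an open set of $w$, so it is $G$ by \eqref{refl}. Thus every small subspace is good.
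\end{proof}

\subsection{The group generated by the centralizers}

Let $\cL<\Aut(X)$ be the group generated by all the $Z_E^\circ$. It contains the image of each $K_E$, and hence the image of $G$.

\begin{prop}\label{amalgam}
The group $\cL$ has the structure of a connected Lie group for which the maps $Z_E^\circ\to\cL$, $G\to\cL$ and $\cL\to\Aut(X)$ are continuous. Its Lie algebra $\fl$ is spanned by the $\fz_E$.
\end{prop}

\begin{proof}
Let $r\ge0$ be a bounded function on an index set. A {\em letter of size $r$} is a family $\exp Y$, indexed by this set, where $Y$ takes values in one fixed $\fz_E$ and $|Y|=O(r)$. Let $\cO(r)$ be the group of families generated by such letters. We use the same symbol for an unspecified member of this group. Thus the number of letters in a member of $\cO(r)$, and the subspaces they come from, do not depend on the index.

\smallskip\noindent{\it Step 1: commutators.} We claim that
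\begin{equation}\label{comm}
[\cO(r),\cO(r')]\subset\cO(rr').
\end{equation}
Given any group of families, consider the subspaces $E$ all of whose letters of size $r$ lie in that group. Coordinates of the second kind in $Z_E$ show that this collection is saturated. By Lemma \ref{saturated}(a), $\cO(r)$ is generated by letters from small subspaces. Fix such a letter, from $E$ say. By Lemma \ref{saturated}(b), $\cO(r')$ is generated by letters from subspaces $E'\supset E$. The commutator of two such letters is computed in the Lie group $Z_{E'}$, and so lies in $\cO(rr')$. Taking $r=1$ shows that $\cO(1)$ normalizes every $\cO(r')$. Now \eqref{comm} follows from the commutator identities.

\smallskip\noindent{\it Step 2: first order terms.} Take the index $\eps\in[-1,1]$. The group $\cO(|\eps|)/\cO(\eps^2)$ is abelian by \eqref{comm}. Let $j(Y)$ be the class of $\exp(\eps Y)$, and let $\cA$ be the subgroup generated by these classes. Substituting $t\eps$ for $\eps$ shows that the kernel of $j:\bigoplus\fz_E\to\cA$ is a linear subspace. So $\cA$ is a real vector space, on which $G$ acts linearly by conjugation. We claim that it is finite dimensional.

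Fix a small $E$ and $Y\in\fz_E$. By Lemma \ref{saturated}(a), it is enough to show that $G\cdot j(Y)$ spans a finite dimensional space. By \eqref{refl}, choose circle subgroups $k_i(t)\subset K_{w_i}$, $1\le i\le\dim G$, whose generators form a basis of $\fg=\Lie G$, with $w_i\notin E$ and $E+\Ha w_i$ positive definite. Put
$$\Phi(t)=k_1(t_1)k_2(t_2)\cdots k_{\dim G}(t_{\dim G})\cdot j(Y).$$
Fix all variables except $t_i$ near $0$, and let $g$ be the product of the factors to the right of $k_i$. Then $k_i$ acts on $\fz_{gE+\Ha w_i}$, and its nonzero frequencies there are among its frequencies on $V$. So $\Phi$ is a trigonometric polynomial of bounded degree in each variable separately. By interpolation it is a trigonometric polynomial near $0$.

Hence the span of $B\cdot j(Y)$ is finite dimensional, and is the same for all small enough neighborhoods $B$ of $1$ in $G$. It is therefore invariant under elements near $1$, and so under $G$. This proves the claim.

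\smallskip\noindent{\it Step 3: approximate multiplication.} Choose $Y_i\in\fz_{E_i}$, $1\le i\le d$, with $E_i$ small, such that the $j(Y_i)$ form a basis of $\cA$. For $v=\sum v_ij(Y_i)$ put
$$e(v)=\exp(v_1Y_1)\cdots\exp(v_dY_d).$$
By \eqref{comm}, $e(v)e(w)=e(v+w)\cO(r^2)$ when $v,w=O(r)$. For $Y$ in a fixed $\fz_E$ we have $\exp Y=e(jY)\cO(|Y|^2)$. This holds for multiples of a basis vector by the definition of $\cA$, and then in general by coordinates of the second kind. Thus every member of $\cO(r)$ has the form $e(w)\cO(r^2)$ with $w=O(r)$.

Fix $i$. By Lemma \ref{saturated}(b) there are finitely many linear maps $\lambda_m:\cA\to\fz_{E'_m}$, with $E'_m\supset E_i$, such that $\sum_m j\lambda_m$ is the identity. Put $B_i(t)=\sum_mj\circ\Ad(\exp(-tY_i))\circ\lambda_m$. Then, for $|t|,|w|\le1$,
$$\exp(-tY_i)\,e(w)\exp(tY_i)=e(B_i(t)w)\,\cO(|w|^2).$$
We have $e(v)\inv e(v+w)=\prod_ih_i\inv\exp(w_iY_i)h_i$, where $h_i=\prod_{m>i}\exp(v_mY_m)$. It follows that
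\begin{equation}\label{lin}
e(v+w)=e(v)\,e(A_vw)\,\cO(|w|^2),
\end{equation}
where the linear map $A_v$ is continuous in $v$ and $A_0$ is the identity. Choose $\rho>0$ such that $A_v$ is invertible for $|v|\le2\rho$.

Let $|v|\le\rho$ and $h\in\cO(\eps)$, with $\eps$ small. By \eqref{lin}, $e(v)h=e(v')\cO(\eps^2)$ with $v'-v=O(\eps)$. Repeating this finitely many times, we get for any fixed $k$
\begin{equation}\label{newton}
e(v)h=e(v')\,\cO(\eps^k),\qquad v'-v=O(\eps).
\end{equation}

\smallskip\noindent{\it Step 4: exact multiplication.} By \eqref{deriv}, $\|\exp Y\|=O(|Y|^\kappa)$ on each $\fz_E$. One exponent $\kappa$ works for all $E$. Indeed there are finitely many $G$-orbits of subspaces, and $|gx-gx'|=O_g((1+|x|)|x-x'|)$ on $F$, with $|x|$ tame. Hence $\|q\|=O(\eps^{k\kappa})$ for $q\in\cO(\eps^k)$. Fix $k>1/\kappa$.

Let $Y$ be a unit vector in a fixed $\fz_E$, let $|v|\le\rho/2$, and let $t>0$ be small. Put $\eps=t/m$ and $v_0=v$. By \eqref{newton} there are $v_1,\dots,v_m$ with
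$$e(v_i)\exp(\eps Y)=e(v_{i+1})q_i,\qquad q_i\in\cO(\eps^k),\qquad v_{i+1}-v_i=O(\eps),$$
uniformly in $i$ and $m$. So $e(v)\exp(tY)=e(v_m)q'_{m-1}\cdots q'_0$, where $q'_i$ is a conjugate of $q_i$ by some $\exp(t'Y)$ with $|t'|\le t$. By \eqref{comm}, $q_i'\in\cO(\eps^k)$ uniformly. The product of the $q_i'$ therefore has length $O(m\eps^{k\kappa})$, which tends to $0$ as $m\to\infty$. Passing to a limit point $v'$ of the $v_m$ gives the exact identity
$$e(v)\exp(tY)=e(v'),\qquad v'-v=O(t).$$
Apply this one letter at a time. It shows that every member of $\cO(r)$ equals $e(v)$ with $v=O(r)$, once $r$ is small.

\smallskip\noindent{\it Step 5: the Lie structure.} Put $U_r=\{e(v):|v|\le r\}$. By Step 4 and \eqref{comm}, for small $r$ we have $U_rU_r\inv\subset U_{O(r)}$, and $\ell U_r\ell\inv\subset U_{O(r)}$ for each fixed $\ell\in\cL$. So the $U_r$ are a base of neighborhoods of $1$ for a group topology on $\cL$. The inclusion in $\Aut(X)$ is continuous, so this topology is Hausdorff. The map $e$ is continuous near $0$ by \eqref{lin} and Step 4, so $\cL$ is locally compact. The maps from the $Z_E^\circ$ are continuous, so $\cL$ is connected. The map from $G$ is continuous by \eqref{refl}.

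By Yamabe's theorem \cite{MZ}, $\cL$ has a compact normal subgroup with Lie quotient. The group $G$ acts trivially on any compact group on which it acts continuously by automorphisms, since the identity component of the automorphism group of a compact group is compact. So this subgroup lies in the Lie group $Z_{\{0\}}$, and $\cL$ is a Lie group.

By Lemma \ref{saturated}(b), the span of all the $\fz_{E'}$ in $\fl$ is preserved by $Z_E^\circ$ for every small $E$. These groups generate $\cL$, so the span is an ideal. The corresponding connected subgroup contains every $Z_E^\circ$, so the span is $\fl$.
\end{proof}

The group $C$ normalizes each $Z_E^\circ$, and $C^\circ\subset\cL$. So $L=C\cL$ is a Lie group with finitely many components. By Mackey's point realization theorem \cite[Appendix B]{Z1} we may assume that it acts pointwise on $X$.

\subsection{Transitivity}

In this subsection frames are $\G_0$-equivariant maps $X\to F$. Choose a basis of $\fl$ inside algebras $\fz_E$ for which $\G_0\cap G_E$ is a cocompact arithmetic lattice in $G_E$. This is possible because such $E$ are dense. Apply Lemma \ref{theta} to these lattices, and write $\exp Y$ in coordinates of the second kind. We find that \eqref{deriv} holds for all $Y\in\fl$ and all frames $\psi$ near $\iota$, with a linear map $\theta_\psi:\fl\to V$ which tends to $\theta=\theta_\iota$ as $\psi\to\iota$.

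Formula \eqref{deriv} determines $\theta$. So $\theta$ is $G$-equivariant and extends the maps already defined on the $\fz_E$. By Proposition \ref{produce} and Lemma \ref{rep}, $\theta(\fl)\supset\fg V$. Hence, for $\psi$ near $\iota$,
\begin{equation}\label{onto}
\theta_\psi(\fl)+V^G=V.
\end{equation}
We now construct a family of frames which moves in the remaining directions $V^G$. Identify $V^G$ with $\Ra^b$. If $b=0$, the cube below is a point.

\begin{lemma}\label{family}
There are a cube $Q\subset V^G$ and a jointly measurable family of frames $\psi_z$, $z\in Q$, as close to $\iota$ as we wish, with the following property. For almost every $z$, uniformly for $|w|\le r$,
$$p\psi_{z+w}=p\psi_z+\psi_zw+o_*(r).$$
\end{lemma}

\begin{proof}
Let $\psi$ be a frame near $\iota$, and let $w\in V^G$ with $|w|\le r$. We first find an equivariant $\psi':X\to F$ with
\begin{equation}\label{step}
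p\psi'=p\psi+\psi w+o_*(r),\qquad\psi'=\psi+o_*(1).
\end{equation}
As in Proposition \ref{produce}, Theorem \ref{stability} gives an equivariant $u=p\psi+\psi w+o_*(r)$. Trivialize $T_uM$ by measurable orthonormal frames. The action on $\Hom(V,T_uM)$ becomes a bounded linear cocycle over $X$, which we extend to the projective compactification. The orthogonal projection of $\psi$ to $T_uM$ is equivariant for this cocycle up to $o_*(1)$. Theorem \ref{stability} gives an equivariant section $\psi'$ within $o_*(1)$ of it. Since $\psi^{\pm1}$ is tame, $\psi'$ is an invertible linear map with positive probability, hence almost everywhere. This proves \eqref{step}.

Let $Q=[0,2^{-j_0})^b$ with $j_0$ large. We assign a frame to each dyadic subcube, starting with $\iota$ for $Q$. The frame of a subcube of side $2^{-j}$ is obtained from that of its parent by \eqref{step}, where $w$ is the difference of their lower corners and $r$ is comparable to $2^{-j}$. The errors sum geometrically. So all these frames stay near $\iota$, and along the cubes containing $z$ they converge almost everywhere to a frame $\psi_z$. If $z$ and $z+w$ lie in the same dyadic cube of side $2^{-j}$, then
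$$p\psi_{z+w}=p\psi_z+\psi_zw+o_*(2^{-j}).$$
Fix $\eps>0$. By Borel--Cantelli, for almost every $z$ and all small $r$, the ball of radius $r$ about $z$ lies in a dyadic cube of side at most $r^{1-\eps}$. For small $\eps$ this gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainG}]
Put $u_z=p\psi_z$. By Lemma \ref{family} and \eqref{deriv}, for almost every $z$ and uniformly for $|Y|,|w|\le r$,
$$u_{z+w}(\exp(Y)x)=u_z(x)+\psi_z(x)\big(\theta_{\psi_z}(Y)+w\big)+o_*(r).$$
Apply Fubini's theorem and Borel--Cantelli along $r=2^{-j}$. For almost every $(x,z)$, the map
$$\Theta_x:\cL\times Q\to M,\qquad\Theta_x(\ell,z')=u_{z'}(\ell x),$$
is then approximately differentiable at $(1,z)$. Its derivative is surjective by \eqref{onto}. Since $\cL$ preserves $\hat\mu$, for almost every $x$ the same holds at almost every point of $\cL\times Q$. Off a null set, such a map agrees with $C^1$ submersions on countably many measurable pieces \cite[3.1.8, 3.1.16]{Fe}. So it takes absolutely continuous measures to absolutely continuous measures.

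Choose $x$, $\ell$ and $z$ independently, with laws $\hat\mu$, a probability measure equivalent to Haar measure on $\cL$, and normalized Lebesgue measure on $Q$. Put $y=u_z(\ell x)$. We have just shown that the law of $(x,y)$ is absolutely continuous with respect to $\hat\mu\times\mathrm{vol}$. Let $(x',\ell',z')$ be a conditionally independent copy of $(x,\ell,z)$ given $y$. Then the law of $(x,x')$ is absolutely continuous with respect to $\hat\mu\times\hat\mu$.

On the other hand, the law of $((\ell x,z),(\ell'x',z'))$ is the relatively independent square of $X\times Q$ over the map $(x,z)\mapsto u_z(x)$. It is $\G_0$-invariant. On almost every ergodic component $z$ and $z'$ are constant, and $(\ell x,\ell'x')$ is a self-joining of $X$. This joining has small $\eta$, because $u_z$ and $u_{z'}$ are close to $p$. By Lemma \ref{graph} and \eqref{small} it is the graph of an element of $L$.

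Thus $x'\in Lx$ almost surely. So the orbit relation of $L$ has positive $\hat\mu\times\hat\mu$ measure. Some orbit has positive measure, and by ergodicity it is conull. Hence $X=L/\Lambda$, where $\Lambda$ is a closed subgroup of finite covolume.

The Lie algebras of the stabilizers define a $G$-equivariant map from $X$ to a Grassmannian of $\fl$. By Poincar\'e recurrence for unipotent elements, its values are almost surely fixed by $G$. So it is constant. The constant subalgebra acts trivially on $X$, and hence is zero. Therefore $\Lambda$ is a lattice, and $(M,\mu)=C\backslash X=C\backslash L/\Lambda$.

It remains to compare dimensions. By Lemma \ref{rep}, the kernel of $\theta:\fl\to V$ is spanned by vectors fixed by some $G_E$ with $E$ small. Such a vector lies in $\fz_E$, and hence in $\fc$. So $\dim L-\dim C=\dim\theta(\fl)\le\dim M$. By \eqref{deriv}, the $C$-invariant map $p:L/\Lambda\to M$ is approximately differentiable almost everywhere. So $\mu$ is carried by countably many Lipschitz images of subsets of $\Ra^{\dim L-\dim C}$. This forces equality when $\mu$ is absolutely continuous.
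\end{proof}

\begin{proof}[Proof of Theorem \ref{mainGamma}]
The induced action of $G$ on the closed manifold $(G\times M)/\G$ is $C^2$ and preserves volume. Its ergodic components are induced from those of $M$, and almost all of them satisfy the entropy formula. For such a component, let $X=L/\Lambda$ be as above, and let $\sigma:X\to G/\G$ be the natural $G$-map. It is $C$-invariant.

By ergodicity the connected group $\cL$ is transitive on $X$. The graph of $\sigma$ carries an ergodic $G$-invariant measure on the homogeneous space $X\times G/\G$ of $\cL\times G$. By Ratner's theorem \cite{Ra}, this measure is carried by a single orbit of its stabilizer. The stabilizer must project onto $\cL$. So the closed subgroup
$$\tilde L=\{(\ell,g)\in L\times G:\sigma\circ\ell=g\circ\sigma\text{ a.e.}\}$$
projects onto $L$. The kernel is central in $G$, hence finite. The group $\tilde L$ contains $C\times\{1\}$ and the diagonal copy of $G$.

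After a change on a null set, $\sigma$ is everywhere $\tilde L$-equivariant. Its fiber over the identity coset is $L_\G/\tilde\Lambda$, where $L_\G=\{(\ell,g)\in\tilde L:g\in\G\}$ and $\tilde\Lambda$ is a lattice in $L_\G$. An isomorphism of induced actions which commutes with the projections to $G/\G$ comes from an isomorphism of the fibers. So our component is isomorphic, as a $\G$-space, to $C\backslash L_\G/\tilde\Lambda$. The claim about dimensions follows from $\dim L_\G=\dim L-\dim G$.
\end{proof}

\end{document}
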